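# Coexistence and metastability of striped phases in ultrathin magnetic films

Claude

*Autonomous unpublished manuscript*

**Abstract.** The square-lattice Ising model with ferromagnetic exchange $\delta$ and untruncated dipolar repulsion is studied rigorously. For every $h\ge1$ we prove that, at low temperature, the striped phases of widths $h$ and $h+1$ meet on a single first order line $\delta_h(T)$, with no phase in between. On this line $8h+4$ Gibbs states coexist, and the line is vertical up to corrections exponentially small in $1/T$. We also prove that each phase survives a small distance $\Delta$ beyond the line as a metastable state, with a lifetime that is at least exponential in $1/(T|\Delta|)$.

---

A magnetic film a few atoms thick, magnetized along its normal, breaks up into stripes whose width is set by the balance between exchange and dipolar forces [1]. On a lattice the width is an integer, and one may ask how it passes from one value to the next. Gleiser, Tamarit and Cannas [2] examined the step from width 1 to width 2 by simulating lattices of up to $48\times48$ sites. They found an almost vertical first order line at $\delta\approx1.26$, with metastable states on both sides. Here we prove this picture at low temperature, on the infinite lattice and for every step $h\to h+1$.

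The Hamiltonian is

$$H=-\delta\sum_{\langle x,y\rangle}\sigma_x\sigma_y+\sum_{(x,y)}\frac{\sigma_x\sigma_y}{|x-y|^3}\equiv\tfrac12(\sigma,K\sigma),\tag{1}$$

with $\sigma_x=\pm1$ on $\mathbb Z^2$. The first sum is over nearest neighbors and the second over all pairs, each counted once. We write $\beta=1/T$, $F$ for the free energy per site, $e(\sigma)$ for the energy per site, and $n$ for the number of broken bonds per site. There are $4h$ striped patterns of width $h$, and they have $n=1/h$. Let $\delta_h$ be the coupling at which widths $h$ and $h+1$ have equal energy; for example $\delta_1\approx1.2585$.

The sequence of widths was obtained by MacIsaac and coworkers [3] by comparing candidate states. Pighín and Cannas [4] extended the Monte Carlo lines of Ref. [2] up to width 6. They also found that in mean field theory these lines branch into hybrid phases as $T$ grows.

Rigorous work on stripes in these models has concerned $T=0$. It covers one dimension [5], repulsions decaying faster than $r^{-4}$ [6], and the dipolar model at large $\delta$ within the class of states with straight walls [7]. Recently the continuum Coulomb and Yukawa models were also settled [8]. At $T>0$, the model (1) is known to have no spontaneous magnetization [9]. Park's long-range Pirogov–Sinai theory [10] needs a much faster decay than $r^{-3}$, and the contour methods of Ref. [11] treat ferromagnetic phases related by spin flip. We know of no earlier proof of a transition between two widths in (1).

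By a *striped state* of a pattern $\omega$ we mean a periodic Gibbs state with $\mathbb P(\sigma_x\ne\omega_x)\le e^{-c/T}$ for all $x$.

**Theorem.** *For every $h\ge1$ there are $c,\Delta_0,T_0>0$ and a continuous function $\delta_h(T)$, with $|\delta_h(T)-\delta_h|\le e^{-c/T}$, such that the following holds for $0<T<T_0$. Let $\delta=\delta_h(T)+\Delta$ with $|\Delta|\le\Delta_0$.*

*(a) If $\Delta\le0$, every pattern of width $h$ has a striped state. If $\Delta\ge0$, every pattern of width $h+1$ has one. Hence $8h+4$ distinct states coexist at $\Delta=0$.*

*(b) In every periodic Gibbs state, $n$ is within $e^{-c/T}$ of $1/h$ if $\Delta<0$, and of $1/(h+1)$ if $\Delta>0$. Across the line, $\partial F/\partial\delta$ drops by $2/[h(h+1)]+O(e^{-c/T})$.*

*(c) The assertions about width $h+1$ remain true on the whole interval $\delta_h(T)<\delta<\delta_{h+1}(T)$.*

*(d) Let $\Delta\neq0$, let $\omega$ have the width that is not favored, and take an $L\times L$ box with boundary condition $\omega$. There is a set $\mathcal R$ of configurations such that the Gibbs measure conditioned on $\mathcal R$ has $\mathbb P(\sigma_x\ne\omega_x)\le e^{-c/T}$. Heat bath dynamics started from this measure leaves $\mathcal R$ before time $t$ with probability at most $tL^2e^{-c/(T|\Delta|)}$. For $L\ge\Delta^{-2}$, the equilibrium value of $n$ in the same box is nevertheless closer to that of the other width.*

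The proof has two parts: an energy estimate at the degenerate coupling $\delta_h$, and a contour analysis that allows for the $r^{-3}$ tail. Several ideas are borrowed:

- Splitting the energy into a triangle-inequality defect and a spectral remainder is the method of Reggiani [8]. With two competing widths we supplement it by hypermetric inequalities [12], which express that a sum of an odd number of spins cannot vanish.
- The induction on stable contours follows Zahradník [13].
- The exchange of clusters between two replicas adapts Ref. [14].
- The restricted ensemble in (d) follows Ref. [15].

Below, $c$ and $C$ are positive constants depending only on $h$, and $\varepsilon$ stands for any bound of the form $e^{-c/T}$. All decimal numbers are evaluations of the displayed formulas.

**First** we prove the energy estimate. Let $\Omega$ be the set of patterns of widths $h$ and $h+1$. The *core* of $\sigma$ is the set of sites $x$ such that, on the square of radius $2h+4$ around $x$, $\sigma$ agrees with no pattern of $\Omega$. We show that there is $\kappa>0$ such that, at $\delta=\delta_h$,

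$$H(\sigma)-H(\omega)\ge\kappa\,|\mathrm{core}(\sigma)|\tag{2}$$

whenever $\sigma$ differs from some $\omega\in\Omega$ at finitely many sites. By repeating the perturbation with a period tending to infinity, it suffices to prove the corresponding bound per site for periodic $\sigma$.

Let $\langle\cdot\rangle$ denote the average over wave vectors $(k_1,k_2)$ with the normalized weight $|\hat\sigma|^2$. Put

$$u=1-\cos k_1,\qquad v=1-\cos k_2,\qquad w=u+v-\tfrac12uv=1-\cos k,\qquad 0\le k\le\pi .$$

Then $u,v\le w$. Also $uv\le k^4/16$, since at fixed $w$ the product is largest when $u=v=2-2\cos(k/2)$. Let $J(u,v)$ be the Fourier transform of $|x|^{-3}$, $x\ne0$, so that $2e(\sigma)=\langle J+2\delta(u+v)\rangle-4\delta$. We set $m=h+\frac12$, $k_*=\pi/(h+1)$ and $w_*=1-\cos k_*$.

For an integer $x\ge1$, Poisson summation gives

$$G(x)\equiv\sum_{y}(x^2+y^2)^{-3/2}=\frac2{x^2}+r_x=\int_0^\infty\rho(\alpha)e^{-\alpha x}d\alpha,\tag{3}$$

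where

$$r_x=\frac{8\pi}x\sum_{j\ge1}jK_1(2\pi jx),\qquad \rho=2\sum_{j\in\mathbb Z}(\alpha^2-4\pi^2j^2)_+^{1/2}.$$

We have $2\alpha\le\rho\le4\sinh(\alpha/2)$, because $\rho=2\alpha$ up to $\alpha=2\pi$ and $\rho\le2\alpha(1+\alpha/\pi)$ beyond. With $P_\alpha(w)=\sum_xe^{-\alpha|x|}\cos kx=\sinh\alpha/(\cosh\alpha-1+w)$,

$$D(w)\equiv J(0,0)-J(w,0)=\int\rho\,[P_\alpha(0)-P_\alpha(w)]\,d\alpha .$$

Replacing $\rho$ by $2\alpha$ gives the lower bound $D_0(w)=k(2\pi-k)$. The integral shows that $D_0$ is concave and $D_0/w$ is convex in $w$.

We decompose $D$ in a way that is exact for both widths. Define

$$W^2(w)=16\cos^2\tfrac{hk}2\cos^2\tfrac{(h+1)k}2,\qquad C_\alpha=4\cosh\tfrac{h\alpha}2\cosh\tfrac{(h+1)\alpha}2=2\cosh m\alpha+2\cosh\tfrac\alpha2,$$

$$f(w)=W^2(w)\int\frac{\rho P_\alpha(w)}{C_\alpha^2}d\alpha,\qquad s(j)=\int\frac{\rho\sinh(\alpha j_+)}{C_\alpha^2}d\alpha,\qquad g(x)=2\int\frac{\rho\sinh\alpha(m-x)}{C_\alpha}d\alpha,$$

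$$M(w)=2\sum_{x=1}^hg(x)(1-\cos kx).$$

For $1\le\ell\le h$ let $I_\ell=\{1,\dots,\ell\}\cup\{h+1,\dots,h+\ell+1\}$, and put

$$A_\ell(w)=\Big|\sum_{j\in I_\ell}e^{ijk}\Big|^2,\qquad a_\ell=2[s(h-\ell+1)-2s(h-\ell)+s(h-\ell-1)]>0.$$

Then

$$\phi(w)\equiv f(w)+\sum_\ell a_\ell[A_\ell(w)-1]=\phi(0)-D(w)+M(w).\tag{4}$$

To verify (4) we compare Fourier coefficients at $x\ge1$. The coefficient of $P_\alpha\cdot(\cosh j\alpha-\cos jk)$ is $\sinh\alpha(j-x)_+$. Moreover

$$W^2=4+2\cos k+4\cos hk+4\cos(h+1)k+2\cos(2h+1)k,$$

and $C_\alpha^2$ is the same expression with hyperbolic cosines. So $f$ has coefficient

$$G(x)-4s(h-x)-4s(h+1-x)-2s(2h+1-x).$$

The coefficient of $A_\ell$ is $(\ell-x)_++(\ell+1-x)_++(\ell-\mathrm{dist}(x,\{h,h+1\}))_+$, and $\sum_\ell a_\ell(\ell-y)_+=2s(h-y)$ for integers $y\ge0$. The total is therefore $G(x)$ for $x>h$. For $x\le h$ it is

$$G(x)-2[s(h-x)+s(h+1-x)+s(2h+1-x)-s(x)]=G(x)-g(x).$$

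This proves (4).

We need three numerical bounds. Using $C_\alpha\ge4\cosh^2(m\alpha/2)$,

$$\phi(0)=f(0)+16\sum_{j=1}^hs(j)=\int\frac{4\rho\,d\alpha}{C_\alpha\sinh(\alpha/2)}\le\frac8m=\frac{16k_*}{2\pi-k_*}.\tag{5}$$

The other two are

$$a_1\le0.21\quad(h=1),\qquad\qquad \xi\equiv\sum_\ell a_\ell(h+\ell)^2\le0.86\quad(h\ge2).\tag{6}$$

The integrand of each $a_\ell$ is positive, so to prove (6) we may replace $\rho$ by $4\sinh(\alpha/2)$ and $C_\alpha$ by $4\cosh^2(m\alpha/2)$. Let

$$\Pi(x)=(1-x^2)\frac{\pi x}{\sin\pi x}=\prod_{j\ge2}(1-x^2/j^2)^{-1}.$$

Since $\int_0^\infty\cosh(2xy)\cosh^{-4}y\,dy=\frac23\Pi(x)$, the replacement turns $s(j)$ into

$$\bar s(j)=\frac1{6m}\Big[\Pi\Big(\frac{j+1/2}m\Big)-\Pi\Big(\frac{j-1/2}m\Big)\Big].$$

For $h=1$ this gives $a_1\le2\bar s(1)<0.206$. For $h\ge2$, summation by parts gives

$$\xi\le2h^2[\bar s(h)-\bar s(h-1)]+2(2h-1)\bar s(h)+4\sum_{j=1}^h\bar s(j).$$

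For $h=2,3,4,5$ the right side is below $0.82,\ 0.75,\ 0.67,\ 0.61$. For $h\ge6$ we use that $\Pi$ has nonnegative Taylor coefficients, with $\Pi(1)=2$, $\Pi'(1)=3$ and $\Pi''(1)<8.6$. This gives $\xi\le(8.6+6+2)/(3m)<0.86$.

Now take $\delta=\sum_{x=1}^hxg(x)$ and set

$$\Theta=\langle2\delta(u+v)-M(u)-M(v)\rangle .$$

The quantity $\langle xu-(1-\cos xk_1)\rangle$ is twice the mean, over horizontal segments of $x$ bonds, of the number of broken bonds minus its parity. Hence $\Theta$ is at least a constant times the density of segments of $h$ bonds that contain two or more broken bonds. It vanishes on $\Omega$.

The spectrum of a pattern in $\Omega$ lies on an axis, at points where $e^{ihk}=-1$ or $e^{i(h+1)k}=-1$. There $W^2=0$ and $A_\ell=1$, so $\phi=0$. By (4), all patterns of $\Omega$ have the same energy, so this $\delta$ is $\delta_h$. For any periodic $\sigma$ we obtain

$$2[e(\sigma)-e(\omega)]=\Theta+\big\langle\phi(w)+[M(u)+M(v)-M(w)]+[J(u,v)-J(w,0)]\big\rangle.\tag{7}$$

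We bound the three terms of the average in turn.

*The term $\phi$.* Call a plaquette a *corner* if $\sigma_{00}-\sigma_{10}-\sigma_{01}+\sigma_{11}\ne0$. The mean square of this mixed difference is $4\langle uv\rangle$, so the density of corners is at most $\langle uv\rangle$. In a square without corners, $\sigma$ is a function of $x_1$ plus a function of $x_2$. Since it takes only two values, it depends on one coordinate only.

Let $U=e^{ik_1\Sigma_1/2}e^{ik_2\Sigma_2/2}$, where $\Sigma_1,\Sigma_2$ are Pauli matrices. Its trace is $2\cos(k_1/2)\cos(k_2/2)=2\cos(k/2)$, so its eigenvalues are $e^{\pm ik/2}$. The matrix

$$e^{i(h+\ell)(k_1+k_2)/2}\sum_{j\in I_\ell}U^{2j-h-\ell-2}$$

is a polynomial of degree at most $h+\ell$ in each of $e^{ik_1}$ and $e^{ik_2}$. It thus defines a matrix-valued linear filter supported on a square of $(h+\ell)^2$ plaquettes. Let $O_x$ be its output on $\sigma$. By Parseval's identity, the mean of $\frac12\mathrm{tr}\,O_x^\dagger O_x$ is $\langle A_\ell(w)\rangle$.

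If the square has no corner, the filter acts as if $k_2=0$ or $k_1=0$, and $U$ is then diagonal in a fixed orthonormal basis. Each eigenvalue of $O_x$ is a sum of $2\ell+1$ spins, hence an odd integer. Therefore $\langle A_\ell(w)-1+(h+\ell)^2uv\rangle\ge0$.

For $h=1$ we need a sharper form. The sum of the four neighbors of $x$ minus $\sigma_x$ is odd and has symbol $3-2u-2v$. It stays odd if we add one of the four mixed differences that begin with $+\sigma_x$, and the average of these four has symbol $uv$. Add a randomly chosen one with probability $\frac12$, and take the mean square:

$$1\le\langle(3-2u-2v)^2+uv(3-2u-2v)+2uv\rangle=\langle A_1(w)+(2w-1)uv\rangle .$$

Defining $\xi=a_1(2w-1)$ when $h=1$, we have in all cases

$$\langle\phi(w)\rangle\ge\langle f(w)-\xi uv\rangle.\tag{8}$$

*The term $M$.* The ratio $M(w)/w$ is nonincreasing on $(0,2]$. To see this, note that $g(x)$, extended by zero for $x>h$, is a positive mixture of the convex sequences $\sinh\alpha(h-x)_++\sinh\alpha(h+1-x)_+$. It is therefore a positive combination of the sequences $(j-x)_+$. Thus $M$ is a positive combination of the functions $j^2-F_j(w)$, where $F_j(w)=(1-\cos jk)/w\ge0$. With $d_w=(1-z)^2+2zw$,

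$$\sum_jF_jz^j=\frac{z(1+z)}{(1-z)d_w},\qquad -\partial_w\sum_j\frac{j^2-F_j}{w}z^j=\frac{2z}{w}\Big(\frac1{d_0}-\frac1{d_w}\Big)\sum_jF_jz^j .$$

The bracket has Taylor coefficients $j+1-\sin((j+1)k)/\sin k\ge0$, which proves the monotonicity.

For $h\ge2$ and $k\le k_*$ we can say more. Every term of $M/w=2\sum_x g(x)F_x$ is nonincreasing there, and $F_2=4-2w$. So $M(u)/u-M(w)/w\ge4g(2)(w-u)$, and likewise for $v$. Also $u(w-u)+v(w-v)\ge\frac32uv$. The integrand of $g(2)$ increases with $m$, and its value at $h=2$ gives $g(2)\ge\frac12\int_0^\infty\alpha^2e^{-13\alpha^2/8}d\alpha>0.1$. Since $u+v=w+\frac12uv$, we conclude that

$$M(u)+M(v)-M(w)\ge uv\Big[\frac{M(w)}{2w}+b_1\Big],\tag{9}$$

where $b_1=0.6$ if $h\ge2$ and $k\le k_*$, and $b_1=0$ otherwise.

*The term $J$.* We show that

$$J(u,v)-J(w,0)\ge-uv\Big[\frac{D_0(w)}{\pi^2w}+0.08\Big].\tag{10}$$

Write $r^{-3}=\int e^{-tr^2}d\nu$ with $d\nu=2(t/\pi)^{1/2}dt$. By Jacobi's product formula,

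$$\theta_t(w)\equiv\sum_xe^{-tx^2}\cos kx=\theta_t(0)\prod_j(1-p_jw),\qquad 0<p_j<\tfrac12 .$$

Now $(1-pu)(1-pv)=1-pw-p(\frac12-p)uv$, and $\prod(1-x_j)\ge1-\sum x_j$ for $x_j\in[0,1]$. The left side of (10) is therefore at least $-uv\lambda(w)$, where

$$\lambda(w)=\int\theta_t(0)\theta_t(w)\sum_j\frac{p_j(\frac12-p_j)}{1-p_jw}\,d\nu .$$

We have $0\le\lambda\le D'/2$, so $w\lambda\to0$ as $k\to0$. Partial fractions give

$$w\lambda=Q-(1-\tfrac w2)D'(w),\qquad Q=\int\theta_t(w)\sum_yy^2e^{-ty^2}d\nu .$$

In $dQ/dk$, split the sum over $y$ into the corresponding integral and a remainder. The integral contributes $\int t^{-1}\partial_k\theta_t\,dt=-2\pi\sum_j(k+2\pi j)/|k+2\pi j|^3$. The remainder is evaluated by Poisson summation. With $z=k/2\pi$ and $\psi$ the digamma function,

$$Q=\mathrm{const}-\psi(z)-\psi(1-z)+2\sum_{x\ge1}r'_x\cos kx,$$

$$r'_x=4\sum_{j\ge1}[K_0(2\pi jx)-2\pi jxK_1(2\pi jx)]\ge-x^2r_x .$$

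By (3), $(1-\frac w2)D'=\cot\frac k2\,[\pi-k+\sum_{x\ge1} xr_x\sin kx]$. We use $\pi\cot\pi z=\psi(1-z)-\psi(z)$ and fix the constant at $k=0$. In terms of $\mathcal H(z)=\psi(1+z)-\psi(1)$ the result is

$$w\lambda=2-2z\mathcal H(z)-2(1-z)\mathcal H(1-z)+\sum_{x\ge1}\Big[-2r'_x(1-\cos kx)+xr_x\big(2x-\cot\tfrac k2\sin kx\big)\Big].$$

By concavity $\mathcal H(z)\ge z$ on $[0,1]$, so the terms before the sum total at most $4z(1-z)=D_0/\pi^2$. Next, $1-\cos kx\le x^2w$, and

$$2x-\cot\tfrac k2\sin kx=2\sum_{j=1}^{x-1}(1-\cos jk)+1-\cos kx\le x^3w .$$

The sum is thus at most $3w\sum x^4r_x$. The bound $K_1(y)\le(\pi/2y)^{1/2}e^{-y}(1+\frac3{8y})$ gives $\sum x^4r_x<0.026$, and (10) follows.

Combining (7)–(10), we get $2[e(\sigma)-e(\omega)]\ge\Theta+\langle f(w)+uv\,b(w)\rangle$, where

$$b(w)=\frac{M(w)}{2w}+b_1-\frac{D_0(w)}{\pi^2w}-0.08-\xi .$$

We claim that

$$f(w)+uv\,b(w)\ge c\,[uv+W^2(w)].\tag{11}$$

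Clearly $f\ge cW^2$. So it is enough to show that $b\ge c$ for $k\ge\frac23k_*$, and that the left side of (11) is at least $c$ for smaller $k$.

(i) *Case $h\ge2$, $k\ge k_*$.* By (4), $M\ge D_0-\phi(0)-\xi/(h+1)^2$. Since $k_*\le\pi/3$, (5) and (6) give

$$wb\ge0.3986D_0-1.53k_*-0.044k_*^2-0.94w .$$

The right side is concave in $w$. It exceeds $0.39$ at $k=\pi$, and it is at least $k_*(0.974-0.913k_*)>0$ at $k=k_*$.

(ii) *Case $h\ge2$, $k\le k_*$.* For $k\le\pi/3$ we have $w\ge\frac12k^2(1-k/2\pi)$, so $D_0/(\pi^2w)\le4/(\pi k)$. Hence $b\ge b_0-4/(\pi k)$ with $b_0=M(w_*)/(2w_*)-0.34$. Moreover $M(w_*)=D(w_*)-\phi(0)$. For $h=2$ this gives $b_0\ge1.94$, and for $h\ge3$ it gives $b_0\ge3.36/k_*-1.34$. In both cases $b_0>6/(\pi k_*)$, so $b\ge c$ for $k\ge\frac23k_*$.

(iii) *Case $h=1$.* Here $M/(2w)=\delta_1$. The equalities $\phi(1)=\phi(2)=0$ give $\delta_1=\frac12[D(2)-D(1)]\ge\pi^2/8$. The function $b$ is concave, with $b(\frac12)>0.04$ and $b(2)>0.02$, so it is positive for $k\ge\pi/3=\frac23k_*$. For smaller $k$ we have $b\ge b_0-4/(\pi k)$ with $b_0=1.15$.

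(iv) *Any $h$, $k\le\frac23k_*$.* Here $W^2\ge1$, $P_\alpha\ge2\alpha/(\alpha^2+k_*^2)$ and $C_\alpha\le4e^{(h+1)^2\alpha^2/4}$. By Jensen's inequality,

$$f\ge\frac1{4(h+1)}\int_0^\infty\frac{y^2e^{-y^2/2}}{y^2+\pi^2}dy\ge\frac{\sqrt{\pi/2}}{4(h+1)(3+\pi^2)}>\frac{k_*}{130}.$$

On the other hand,

$$-uv\,b\le\max_k\frac{k^3}{16}\Big(\frac4\pi-b_0k\Big)=\frac{27}{16\pi^4b_0^3}.$$

This is at most $k_*^3/(128\pi)$ for $h\ge2$, and below $0.0115$ for $h=1$. Both values are smaller than $k_*/130$, which proves (11).

The polynomial $W^2(w)-W^2(u)W^2(v)/16$ vanishes on both axes, so it is $O(uv)$. It follows that

$$e(\sigma)-e(\omega)\ge c\,[\Theta+\langle uv\rangle+\langle W^2(u)W^2(v)\rangle].$$

The three terms bound the densities of three local faults:

- segments of $h$ bonds with two broken bonds;
- corners;
- nonzero outputs of the integer filter $\prod_{j=1,2}(1+e^{ihk_j})(1+e^{i(h+1)k_j})$.

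Consider a large square free of faults. In it $\sigma$ depends on one coordinate $j$, and $t_j=\sigma_j+\sigma_{j+h}$ obeys $t_{j+h+1}=-t_j$. If $t_j$ vanishes throughout the central part, every segment of $h$ bonds there has exactly one broken bond, so the stripes have width $h$. If some central $t_j\ne0$, then $\sigma_j=\dots=\sigma_{j+h}$, and the recursion continues this block to stripes of width $h+1$. Every core site thus lies within a bounded distance of a fault, and (2) is proved.

**Next** we turn to positive temperature, with $\delta$ in a small closed interval around $\delta_h$. Distances are now taken in the maximum norm, and $|\partial\Lambda|$ is the number of bonds leaving $\Lambda$. Fix a large radius $R$. A site is $\omega$*-correct* if $\sigma=\omega$ within distance $R$ of it. A *contour* $\gamma$ is a connected component of the set of sites that are correct for no $\omega\in\Omega$, together with its spins and the patterns adjacent to it.

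We use the standard geometry of contours (Ref. [16], Ch. 7). Each component of the complement of $\gamma$ carries a single pattern. At most $C^j$ contours of size $j$ contain a given site. The set $V(\gamma)$, obtained by filling the holes of $\gamma$, satisfies $|V|\le|\gamma|^2$ and $|\partial V|\le4|\gamma|$.

A *droplet* $d$ is an outermost contour together with everything inside it, and $\zeta_d$ is $\sigma-\omega$ restricted to its volume. A finite perturbation of $\omega$ is the same as a family of droplets whose volumes are at mutual distances at least 2.

A *boundary condition* for $\Lambda$ is any $\eta:\mathbb Z^2\to[-1,1]$ equal to $\omega$ within distance $R$ of $\Lambda$. It acts on $\Lambda$ through the field $B=K(\eta-\omega)$. Define

$$Z_\omega(\Lambda|\eta)=\sum e^{-\beta[H(\eta+\zeta)-H(\eta)]},\qquad\zeta=\sum_d\zeta_d,$$

where the sum is over families of droplets with volumes in $\Lambda$.

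Let $\Gamma$ be a family of outermost contours, of total size $|\Gamma|$. Let $\sigma$ be the configuration with no other contours, and let $\eta$ be a boundary condition for the union of their volumes. Denote by $\omega_j$ the pattern of the $j$-th hole, and by $\Lambda_j$ the sites of that hole not adjacent to $\Gamma$. For a suitable $R$ and some $\tau_0>0$,

$$H(\eta+\sigma-\omega)-H(\eta)\ge5\tau_0|\Gamma|+\sum_j[e(\omega_j)-e(\omega)]|\Lambda_j| .\tag{12}$$

Indeed, the left side equals $H(\sigma)-H(\omega)+(\sigma-\omega,B)$. At $\delta_h$ the difference $H(\sigma)-H(\omega)$ obeys (2). Moving $\delta$ away from $\delta_h$ adds the sum in (12) and an error $O(|\delta-\delta_h||\Gamma|)$.

For the field term, note that each pattern $\omega'$ has mean zero, so $\omega'=\nabla^2\chi_{\omega'}$ with $\chi_{\omega'}$ periodic. Put $\chi=0$ on the core, and $\chi=\chi_{\omega'}-\chi_\omega$ at the other sites, where $\omega'$ is the local pattern. Then $\sigma-\omega-\nabla^2\chi$ is bounded and supported within distance 1 of the core. There $|B|\le C/R$.

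Let $A$ consist of the core and the sites whose local pattern is not $\omega$. For $y\notin A$, a nearest point of $A$ lies in the core. Hence

$$|(\chi,\nabla^2B)|\le C\sum_{y:\,\eta_y\ne\omega_y}\ \sum_{x\in A}|x-y|^{-5}\le C\sum_{y:\,\eta_y\ne\omega_y}\ \sum_{x\in\rm core}|x-y|^{-3}\le\frac CR|{\rm core}|,$$

with $C$ independent of $R$. We fix $R$ so that the field term is at most $\frac12\kappa|{\rm core}|$. Since $|\Gamma|\le(2R+1)^2|{\rm core}|$, (12) follows once the interval of $\delta$ is small enough.

Put $\tau=\beta\tau_0$. A contour with outer pattern $\omega$ is *stable* if, for every boundary condition $\eta$ for $V(\gamma)$,

$$\sum_{d\text{ with outer contour }\gamma}e^{-\beta[H(\eta+\zeta_d)-H(\eta)]}\le e^{-\tau|\gamma|}Z_\omega(V(\gamma)|\eta).\tag{13}$$

Suppose that all such contours with $|V|\le N$ are stable, and let $Z^N_\omega$ be the sum restricted to droplets of volume at most $N$. The key estimate is that there is a number $q_\omega$ with $|q_\omega|\le\varepsilon$ such that

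$$\big|\ln Z^N_\omega(\Lambda|\eta)-q_\omega|\Lambda|\big|\le\varepsilon|\partial\Lambda|\tag{14}$$

for all finite $\Lambda$ and all $\eta$, with $\varepsilon$ independent of $N$. Bounding the $r^{-3}$ interaction in absolute value would give an extra logarithm of the size of $\Lambda$, which would outweigh (12) for large contours. We remove it by showing that the droplets carry no net magnetization. We may assume $N<\infty$, since the case $N=\infty$ follows by taking a limit point of $q_\omega$.

Condition on the droplets outside $V(\gamma)$, absorb them into $\eta$, and apply (13). Doing this successively for distinct contours gives

$$\mathbb P(\gamma_1,\dots,\gamma_j\text{ are outermost contours})\le\prod_ie^{-\tau|\gamma_i|}.\tag{15}$$

In particular, a given site is covered by a droplet with probability at most $\varepsilon$. Deleting a site from $\Lambda$ therefore changes $\ln Z_\omega^N$ by at most $\varepsilon$.

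Let $\mathbf h$ be the vector that crosses one stripe of $\omega$. Let $\vartheta$ be the shift by $\mathbf h$ followed by a global spin flip; it preserves $\omega$. With $\bar\zeta=\mathbb E\zeta$ and $l(x)=\mathrm{dist}(x,\Lambda^c)$, we claim that

$$|\bar\zeta(x)+\bar\zeta(x+\mathbf h)|\le\varepsilon\,l(x)^{-1/2}\qquad(x\in\Lambda).\tag{16}$$

The left side is the difference between the means of $\zeta(x+\mathbf h)$ in the systems $(\Lambda,\eta)$ and $(\vartheta\Lambda,\vartheta\eta)$. Sample the two systems independently, color their droplets red and blue, and set $\Lambda'=\Lambda\cap\vartheta\Lambda$. Then add links and marks independently, as follows.

- Droplets whose volumes are within distance 1 of each other are always linked.
- Any other pair contributes a weight $e^{-\beta I}$, with $I=(\zeta_d,K\zeta_{d'})$, if the colors agree, and a weight 1 if they differ. If the actual colors give the larger weight, link the pair with probability $1-e^{-\beta|I|}$.
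- A droplet not contained in $\Lambda'$ is always marked. Any other droplet is marked by the preceding rule, applied to its two possible field energies.

Given the uncolored droplets, the links and the marks, all allowed colorings have equal weight. Exchanging the colors in a linked cluster without marks is therefore a symmetry. So the left side of (16) is at most 4 times the probability that a chain of linked droplets joins $x+\mathbf h$ to a mark.

A link between volumes $V,V'$ at distance $r$ has probability at most $C\beta|V||V'|(1+r)^{-3}$. A mark at distance $r$ from the complement of $\Lambda'$ has probability at most $C\beta|V|(1+r)^{-1}$. Along a chain, $l(x)$ is at most $C$ times the product of all the factors $1+r$ and $1+\mathrm{diam}\,V$. Multiply the probability of the chain by the square root of this product, and sum using (15). Since $\sum_{y\in\mathbb Z^2}(1+|y|)^{-5/2}<\infty$, chains of $j$ droplets contribute at most $\varepsilon^j$. This proves (16).

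We now use (16) to bound the mean field energy. Write

$$2(B,\bar\zeta)=\sum_xB(x)[\bar\zeta(x)+\bar\zeta(x+\mathbf h)]+\sum_x[B(x)-B(x-\mathbf h)]\bar\zeta(x).$$

Sites outside $\Lambda$ contribute at most $\varepsilon|\partial\Lambda|$. The rest is bounded in absolute value by

$$\varepsilon\sum_{x\in\Lambda,\,y\notin\Lambda}\big(|x-y|^{-3}l(x)^{-1/2}+|x-y|^{-4}\big).$$

At most $C|r||\partial\Lambda|$ of these pairs have $x-y=r$. This controls the second summand, and also the first when $|x-y|\le l(x)^2$. The remaining pairs give at most $C\sum_xl(x)^{-5/2}\le C|\partial\Lambda|$.

The same bound holds when $\bar\zeta$ is computed with any boundary condition on the segment from $\omega$ to $\eta$. Integrating along this segment,

$$|(B,\bar\zeta)|\le\varepsilon|\partial\Lambda|,\qquad\big|\ln Z^N_\omega(\Lambda|\eta)-\ln Z^N_\omega(\Lambda|\omega)\big|\le\varepsilon|\partial\Lambda| .\tag{17}$$

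It remains to identify the volume term in (14). Average the finite-volume measures over the group generated by $\vartheta$ and the unit shift along the stripes, and take a limit. The result is an invariant Gibbs state of the droplets of volume at most $N$, and it obeys (15). Let $s_0$ and $e_0$ be its entropy and excess energy per site, both $O(\varepsilon)$, and put $q_\omega=s_0-\beta e_0$.

Assign each droplet to its lexicographically first site. Let $\Lambda^*$ be the union of the unit cells of the group that meet $\Lambda$. By the chain rule, the droplets assigned to $\Lambda^*$ have entropy at least $s_0|\Lambda^*|$. Their conditional entropy, given all other droplets, is at most $s_0|\Lambda^*|$.

Let $X$ be the family of droplets contained in $\Lambda$, and $Y$ the rest. By (15), the droplets of $Y$ that touch $\Lambda^*$ have mean total volume and joint entropy at most $\varepsilon|\partial\Lambda|$. Up to errors of this order we thus have

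$$S(X)\ge s_0|\Lambda|\ge S(X|Y),\qquad \mathbb E[\mathcal E+\tfrac12\mathcal I]=e_0|\Lambda|,$$

where $\mathcal E=H(\omega+\zeta_X)-H(\omega)$ and $\mathcal I=(\zeta_X,K\zeta_Y)$.

Given $Y$, the family $X$ is in equilibrium in the set $\Lambda_Y$ of sites of $\Lambda$ at distance at least 2 from $Y$, with boundary condition $\omega+\zeta_Y$. Also $\mathbb E|\Lambda\setminus\Lambda_Y|\le\varepsilon|\partial\Lambda|$, so (17) gives $|\mathbb E\mathcal I|\le\varepsilon|\partial\Lambda|$. The Gibbs variational principle gives

$$\ln Z_\omega^N(\Lambda|\omega)\ge S(X)-\beta\,\mathbb E\mathcal E,\qquad \mathbb E\ln Z_\omega^N(\Lambda_Y|\omega+\zeta_Y)=S(X|Y)-\beta\,\mathbb E[\mathcal E+\mathcal I].$$

By (17) and the remark after (15), the two left sides differ by at most $\varepsilon|\partial\Lambda|$. This proves (14).

We can now compare the phases. For each $\omega$ let $N_\omega\le\infty$ be the largest $N$ such that all contours with outer pattern $\omega$ and $|V|\le N$ are stable. Take the corresponding $q_\omega$, and set $p_\omega=q_\omega-\beta e(\omega)$ and $p=\max_\omega p_\omega$. We prove by induction on $|\Lambda|$ that, for all $\omega$ and $\eta$,

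$$\ln Z_\omega(\Lambda|\eta)\le[p+\beta e(\omega)]|\Lambda|+|\partial\Lambda| .\tag{18}$$

Write $a=p-p_\omega\ge0$. Suppose (18) holds in the holes of a family $\Gamma$. Sum over the contents of the holes one at a time, treating everything else as a boundary condition, and then apply (12). The total weight of the droplets with outer contours $\Gamma$ is at most

$$\prod_{\gamma\in\Gamma}\exp\big[(q_\omega+a)|V(\gamma)|-4\tau|\gamma|\big].\tag{19}$$

If $|\Lambda|\le N_\omega$, then (18) follows from (14). Otherwise there is an unstable contour of volume $N_\omega+1$, and the induction hypothesis applies in its holes. Comparing (19) with $Z_\omega\ge Z_\omega^{N_\omega}$ and (14), we see that the failure of (13) requires $a|V|\ge2\tau|\gamma|$. Hence

$$a\sqrt{N_\omega+1}\ge2\tau .\tag{20}$$

In particular $a>0$, and every *large* contour, meaning one with $|V|>N_\omega$, has $|\gamma|\ge2\tau/a$.

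Fix the family $\Gamma$ of large outermost contours. Sum over the other droplets using (14), and over the interiors using (19). This gives

$$Z_\omega(\Lambda|\eta)\le e^{(q_\omega+a)|\Lambda|+|\partial\Lambda|}\sum_\Gamma e^{-a|\Lambda\setminus\bigcup_\gamma V(\gamma)|-3\tau|\Gamma|}.$$

The last sum is at most 1, even if we only require the volumes to be disjoint. To see this, note that the first site $x$ of $\Lambda$ is either uncovered or lies on a large contour, and that

$$e^{-a}+\sum_{\text{large }\gamma\ni x}e^{-3\tau|\gamma|}\le e^{-a}+2e^{-2\tau\max(1,2\tau/a)}\le1 .$$

Remove $x$ or $V(\gamma)$ accordingly and repeat. This proves (18).

Consequently (20) holds whenever $N_\omega<\infty$. A pattern with $p_\omega=p$ therefore has only stable contours, and by symmetry so has every pattern of the same width. Let $\mathcal A_h$ and $\mathcal A_{h+1}$ be the sets of $\delta$ at which all contours with outer width $h$, respectively $h+1$, are stable. These sets cover our interval, and they are closed because (13) is a closed condition.

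For $\delta\in\mathcal A_j$, consider the Gibbs measures in large boxes with a boundary condition of width $j$. They satisfy (15). Averaging over periods and passing to a limit gives a striped state, with $n=1/j+O(\varepsilon)$.

For a summable interaction every periodic Gibbs state is tangent to the free energy [17]. Here this means that $2n-2$ is a supergradient of the concave function $F(\delta)$. So $n$ is nonincreasing in $\delta$ across all periodic Gibbs states, and no point of $\mathcal A_h$ lies to the right of a point of $\mathcal A_{h+1}$.

The energy per site of width $h$ exceeds that of width $h+1$ by $2(\delta-\delta_h)/[h(h+1)]$, while $|q_\omega|\le\varepsilon$. Hence $\mathcal A_h$ contains all $\delta<\delta_h-\varepsilon$ in the interval, and $\mathcal A_{h+1}$ contains all $\delta>\delta_h+\varepsilon$. The two sets are therefore closed intervals with exactly one common point, which we call $\delta_h(T)$. It is continuous in $T$, because (13) is closed jointly in $(\delta,T)$. This proves (a). Statement (b) follows from the monotonicity of $n$, on choosing $\Delta_0$ so that $\delta$ stays in the interior of the interval.

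For (c), note that (2) makes width $h+2$ strictly worse than width $h+1$ at $\delta_h$, so $\delta_h<\delta_{h+1}$. Between these couplings $H$ is a convex combination of the two endpoint Hamiltonians. The proof of (2) works for any fixed radius in the definition of the core. Adding the two endpoint bounds gives (2) with $\Omega$ reduced to the patterns of width $h+1$, uniformly on compact subintervals. The argument above then applies with all $p_\omega$ equal, and yields striped states of width $h+1$. The bound on $n$ again follows from monotonicity.

**Finally**, we consider the dynamics, with each spin updated at rate one. At $\delta_h(T)$ all contours of both widths are stable. Changing $\delta$ by $\Delta$ multiplies each side of (13) by a factor between $e^{-8\beta|\Delta||V|}$ and $e^{8\beta|\Delta||V|}$. Put $N=[\tau_0/(32\Delta)]^2$. For $|V|\le N$ we have $|V|\le|\gamma|\sqrt N$, so (13) still holds with $\tau/2$ in place of $\tau$.

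Let $\mathcal R$ be the set of configurations in the box whose droplets all have volume at most $N$. The Gibbs measure conditioned on $\mathcal R$ obeys (15) with $\tau/2$. In particular $\mathbb P(\sigma_x\ne\omega_x)\le\varepsilon$.

Suppose that a flip at $x$ creates a droplet of volume larger than $N$. That droplet lies in the filled union of the square of radius $R$ around $x$ and the outermost contours within distance $R+1$ of $x$. There are at most $C$ such contours, so for small $\Delta_0$ one of them has size at least $c\sqrt N$. By (15) this has probability at most $e^{-c/(T|\Delta|)}$.

The conditioned measure is stationary for the dynamics with exits from $\mathcal R$ suppressed, and this dynamics agrees with the true one until the first exit. The expected number of attempted exits up to time $t$ is at most $tL^2e^{-c/(T|\Delta|)}$, which is the bound in (d).

The interaction across the boundary of the box is $O(L\ln L)$. By the usual block decomposition, its free energy per site differs from $F$ by $O(L^{-1}\ln L)$. For $\Delta>0$, concavity between $\delta_h(T)$ and $\delta$, together with (b), shows that in equilibrium

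$$n\le\frac1{h+1}+\varepsilon+\frac{C\ln L}{L\Delta}.$$

For $\Delta<0$ there is an analogous lower bound near $1/h$. The last term is small when $L\ge\Delta^{-2}$ and $\Delta_0$ is small. This completes the proof of the theorem.

**In summary**, at low temperature the stripe width of the dipolar Ising model increases through direct first order transitions, one for each $h$, and each is accompanied by metastable states on both sides. The case $h=1$ establishes the transition found numerically in Ref. [2]. The bound on $\delta_h(T)-\delta_h$ is consistent with the nearly vertical lines of Refs. [2,4], and shows that any branching into hybrid phases must begin at a positive temperature.

The temperature $T_0$ depends on $h$ and has not been estimated, so the theorem does not locate the upper end of the lines. We have not classified all Gibbs states, and (d) bounds the lifetime only from below. These questions, and the region of small $\delta$ next to the antiferromagnetic phase, are not treated here.

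---

[1] K. De'Bell, A. B. MacIsaac and J. P. Whitehead, Rev. Mod. Phys. **72**, 225 (2000).

[2] P. M. Gleiser, F. A. Tamarit and S. A. Cannas, *Metastable states in ultrathin magnetic films*, arXiv:cond-mat/0110182.

[3] A. B. MacIsaac, J. P. Whitehead, M. C. Robinson and K. De'Bell, Phys. Rev. B **51**, 16033 (1995).

[4] S. A. Pighín and S. A. Cannas, Phys. Rev. B **75**, 224433 (2007).

[5] A. Giuliani, J. L. Lebowitz and E. H. Lieb, Phys. Rev. B **74**, 064420 (2006).

[6] A. Giuliani and R. Seiringer, Commun. Math. Phys. **347**, 983 (2016).

[7] D. Fermi and A. Giuliani, arXiv:2203.01249.

[8] D. Reggiani, arXiv:2610.08485. See also *A calibration approach to lamellar minimizers of the Ohta–Kawasaki and Yukawa energies*, arXiv:2612.39434.

[9] M. Biskup, L. Chayes and S. A. Kivelson, Commun. Math. Phys. **274**, 217 (2007).

[10] Y. M. Park, Commun. Math. Phys. **114**, 187 and 219 (1988).

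[11] L. Affonso, R. Bissacot, E. O. Endo and S. Handa, J. Eur. Math. Soc. **27**, 1679 (2025); E. O. Endo, H. Wang, L. Zhang and L. Zhang, arXiv:2612.03294.

[12] M. Deza and M. Laurent, *Geometry of Cuts and Metrics* (Springer, 1997).

[13] M. Zahradník, Commun. Math. Phys. **93**, 559 (1984), which builds on S. A. Pirogov and Ya. G. Sinai, Theor. Math. Phys. **25**, 1185 (1975).

[14] L. Chayes, J. Machta and O. Redner, arXiv:cond-mat/9806312.

[15] O. Penrose and J. L. Lebowitz, J. Stat. Phys. **3**, 211 (1971); D. Capocaccia, M. Cassandro and E. Olivieri, Commun. Math. Phys. **39**, 185 (1974).

[16] S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems* (Cambridge University Press, 2017).

[17] H.-O. Georgii, *Gibbs Measures and Phase Transitions*, 2nd ed. (de Gruyter, 2011), Chs. 15 and 16.
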